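\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assump}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ti}{\widetilde}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\title[Linearization and viscosity at positive temperature]{Linearization and viscosity in atomistic dynamics at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider an infinite string of atoms in $\R^d$, $d\ge2$, joined by frame-indifferent anharmonic springs and moving by Newton's equations at fixed positive temperature and tension. There is no noise, no friction, and no smallness or ergodicity assumption. We prove that transverse motions converge to solutions of the wave equation. We then show that the Green--Kubo limit defining the transverse viscosity exists and is finite, that it is positive except in degenerate cases, and that the first correction to the wave equation is the corresponding Kelvin--Voigt term. By contrast, the Green--Kubo heat conductivity with cutoff $\lambda$ diverges at least like $\lambda^{-1/3}$. In all three results, the balance of angular momentum takes the place of the ergodic hypothesis.
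\end{abstract}

\maketitle

\section{Introduction}

At zero temperature, the derivation of elasticity from atomistic models is well developed. Linear elastic energies arise as $\Gamma$-limits when the lattice spacing $\eps$ and the strain amplitude $\delta$ vanish together \cite{BSV,Schmidt}. Smooth solutions of nonlinear elastodynamics are approximated by Newtonian trajectories \cite{Braun,EM,OT}.

Our starting point is the work of \textsc{Friedrich, Seitz, \& Stefanelli} \cite{FSS}, who carry out the simultaneous limit $\eps,\delta\to0$ for the equation of motion and obtain damped linear elastodynamics. Their data have energy $O(\delta^2)$ per atom, and their damping is already present in the atomistic equation. This leaves two questions. Does linearization survive at positive temperature, where the thermal energy is much larger than that of the wave and every spring is in its nonlinear range? Can the damping be derived from conservative forces?

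Both are instances of long-standing problems in statistical mechanics \cite{BLR,SpohnBook}. For the first, one has to replace the microscopic stress by a function of the conserved fields. The usual route needs ergodicity of the infinite system. It has been carried out after adding noise to the dynamics, starting with \textsc{Olla, Varadhan, \& Yau} \cite{OVY}; see \cite{EO,OX} for anharmonic chains. Without noise, results are available for solvable models such as harmonic chains \cite{BHO} and hard rods \cite{BS}.

For the second question, one has to control the time integral of an equilibrium correlation function, the Green--Kubo formula. This has been done for hard rods \cite{BS,SpohnBook} and for two hard disks on a torus \cite{BuSp}. In \cite{CLO}, the heat equation is derived for a harmonic chain driven by a fast external chaotic field. For general Hamiltonian chains, quadratic functions of conserved fields give \emph{lower} bounds on transport coefficients, see \textsc{Prosen} \cite{Prosen}, \textsc{Doyon} \cite{DoyonDiff}, and \cite{MDY}. Heat conduction in momentum-conserving chains is predicted to be anomalous \cite{LLP,SpohnNFH}. This has been proved for special interactions with noise \cite{BBO,BG}, and bounds under clustering hypotheses are given in \cite{DoyonDiff}.

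In this paper we answer both questions for the transverse motion of a stretched string, for a general anharmonic spring and at every temperature. We also prove that its heat conductivity is infinite. We know of no earlier proof in the literature that a Green--Kubo coefficient is finite and nonzero for a general class of anharmonic Hamiltonian lattices.

We outline the results here and give precise statements in Section~\ref{sec:setting}. The positions $y_x\in\R^d$, $x\in\Z$, solve
\[
\ddot y_x=DW(y_{x+1}-y_x)-DW(y_x-y_{x-1}),
\]
where $W$ is frame indifferent. In equilibrium at temperature $\theta$ and tension $\tau e_1$, the mean bond is $ae_1$. Put $c^2=\tau/a$. We show that the scaled transverse displacement follows
\begin{equation}\label{eq:wave}
\partial_{tt}w=c^2\partial_{XX}w
\end{equation}
for all initial laws with relative entropy $O(\delta^2/\eps)$. This is the thermal counterpart of the energy bound in \cite{FSS}. For a gently plucked string, the mean strain is described up to $o(\eps)$ by the Kelvin--Voigt equation
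\begin{equation}\label{eq:KV}
\partial_{tt}w=c^2\partial_{XX}w+\eps\nu\,\partial_{XXt}w,
\end{equation}
where $\nu<\infty$ is given by the Green--Kubo formula.

The proof starts from the fact that the force in a spring is parallel to the spring. It follows that the nonlinear part of the transverse stress is \emph{exactly} the wedge product of the strain and stress fluctuations. By the balance of angular momentum, this product has a div--curl structure in the sense of \cite{Murat}: its short wavelengths contribute only a space-time divergence. This gives \eqref{eq:wave} and an upper bound on $\nu$. Over a time $s$, only wavelengths of order $s$ remain. We show that at these wavelengths the longitudinal correlations always converge and decouple from the transverse waves, which identifies $\nu$. The resulting expression has the form of the ``diffusion from convection'' in \cite{DoyonDiff,MDY}; the new point is that it is the entire viscosity. Finally, long transverse waves carry heat and live long, and a variant of \textsc{Mazur}'s bound \cite{Mazur} shows that the conductivity diverges.

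Section~\ref{sec:setting} contains the model and the main result, Theorem~\ref{thm:main}. Its three parts are proved in Sections~\ref{sec:conv}, \ref{sec:visc}, and \ref{sec:heat}. Two standard tools are collected in the Appendix.

\section{Setting of the problem and main result}\label{sec:setting}

Throughout, $s$ and $x$ denote microscopic time and position, and $t=\eps s$ and $X=\eps x$ their macroscopic counterparts. For a sequence $g$ we write $|g|$ for its $\ell^2$-norm, $\nabla^+g_x=g_{x+1}-g_x$, and $\nabla^-g_x=g_x-g_{x-1}$. The relative entropy is $H(\PP'|\PP)=\int\log(\mathrm d\PP'/\mathrm d\PP)\dd\PP'$. Constants $C$ may depend on $d,W,\theta,\tau$ and on fixed test functions, but not on $\eps$ or $\delta$.

\subsection{Lattice model}

Let $d\ge2$. A configuration is a sequence $\omega=(r_x,p_x)_{x\in\Z}$ of \emph{bonds} $r_x=y_{x+1}-y_x\in\R^d$ and \emph{momenta} $p_x\in\R^d$.

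\begin{assump}\label{ass}
The spring energy $W\colon\R^d\to\R$ has the following properties.
\begin{enumerate}[label=\emph{(\roman*)}]
\item $W(Rr)=W(r)$ for all $R\in\mathrm{SO}(d)$ and $r\in\R^d$.
\item $W$ is $C^2$ and $D^2W$ is bounded.
\item $\liminf_{|r|\to\infty}W(r)/|r|^2>0$.
\end{enumerate}
\end{assump}

An example is a Hookean spring of positive rest length, smoothed near $r=0$, plus any radial function in $C^2_c(\R^d)$. With the \emph{stress} $\sigma_x=DW(r_x)$, the equation of motion is
\begin{equation}\label{eq:newton}
\dot r_x=\nabla^+p_x,\qquad \dot p_x=\nabla^-\sigma_x .
\end{equation}
Fix $\theta,\tau>0$. The \emph{Gibbs measure} $\PP$, with expectation $\E$, is the product measure whose one-site density is proportional to
\[
\exp\Big(-\frac1\theta\Big(\frac{|p|^2}{2}+W(r)-\tau\,r\cdot e_1\Big)\Big).
\]
Equation \eqref{eq:newton} defines a global flow preserving $\PP$, see Lemma~\ref{lem:cone}. Since $W$ is radial, the flow commutes with the \emph{reflection} $e_2\mapsto-e_2$. It is reversed by $p\mapsto-p$. Both maps preserve $\PP$.

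We have $\E\sigma_0=\tau e_1$ and $\E r_0=ae_1$, where $a=a(\theta,\tau)>0$. Set
\[
c=\sqrt{\tau/a},\qquad \ti r=r-ae_1,\qquad \ti\sigma=\sigma-\tau e_1 .
\]
The components of $\ti r,p,\ti\sigma$ along $e_1$ are denoted by $r^\parallel,p^\parallel,\sigma^\parallel$, and those along $e_2$ by $r^\perp,p^\perp,\sigma^\perp$. All transverse directions are equivalent, so we only consider $e_2$. We will use
\begin{equation}\label{eq:static}
\E[\ti\sigma_0\otimes\ti r_0]=\theta\,\mathrm{Id},\qquad \E(r_0^\parallel)^2=\theta\,\partial_\tau a,\qquad \E(r_0^\perp)^2=\theta/c^2 .
\end{equation}
The first identity is an integration by parts and the second a differentiation in $\tau$. For the third, let $\varrho$ be the density of $r_0$ and use that the derivative of $r^\perp\varrho$ along rotations of the $(e_1,e_2)$-plane has integral zero.

The \emph{residual stress} and the \emph{heat current} are
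\[
j_x=\sigma_x^\perp-c^2r_x^\perp,\qquad J_x=-p_{x+1}\cdot\ti\sigma_x .
\]
They are the transverse stress and the energy current minus their projections onto the conserved densities, as the Green--Kubo formulas require \cite{SpohnBook}.

\subsection{Main result}

The \emph{scaled transverse strain} and \emph{velocity} are the random distributions
\[
\langle\mathsf r_{\eps\delta}(t),\varphi\rangle=\frac\eps\delta\sum_x\varphi(\eps x)\,r_x^\perp(t/\eps),\qquad
\langle\mathsf p_{\eps\delta}(t),\varphi\rangle=\frac\eps\delta\sum_x\varphi(\eps x)\,p_x^\perp(t/\eps).
\]

We also treat travelling waves of amplitude one. Let $F\in C^\infty(\R;\R^d)$ satisfy $|F|\equiv a$ and $F=ae_1$ outside a compact set. Put $F_x(s)=F(\eps(x-cs))$ and $V_x(s)=-c(F_x(s)-ae_1)$. The \emph{local Gibbs measure} $\PP^F_s$ is the product measure whose density at site $x$ is proportional to
\[
\exp\Big(-\frac1\theta\Big(\frac{|p-V_x(s)|^2}{2}+W(r)-c^2F_x(s)\cdot r\Big)\Big).
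\]
Under $\PP_s^F$, the means of $r_x,p_x,\sigma_x$ are $F_x,V_x,c^2F_x$, by rotation invariance.

\begin{theorem}[Linearization and transport at positive temperature]\label{thm:main}
Let Assumption~\emph{\ref{ass}} hold, let $\theta,\tau>0$, and let $\varphi\in C_c^\infty(\R)$.

\smallskip
\noindent\underline{\emph{Convergence of solutions:}}
Let $\eps,\delta\in(0,1)$ and let the initial law $\PP'$ satisfy $H(\PP'|\PP)\le K\delta^2/\eps$. Let $w$ solve \eqref{eq:wave} with $\partial_Xw(0)=\mathsf r_{\eps\delta}(0)$ and $\partial_tw(0)=\mathsf p_{\eps\delta}(0)$. Then, for all $t\ge0$,
\begin{equation}\label{eq:main1}
\E'\big|\langle\mathsf r_{\eps\delta}(t)-\partial_Xw(t),\varphi\rangle\big|+\E'\big|\langle\mathsf p_{\eps\delta}(t)-\partial_tw(t),\varphi\rangle\big|\le C(1+t)\Big(K\delta+\frac\eps\delta\Big),
\end{equation}
with the same $C$ for all translates of $\varphi$. Moreover, if the initial law is $\PP_0^F$, then the law $\PP'_s$ at time $s$ satisfies
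\begin{equation}\label{eq:main2}
H\big(\PP'_{t/\eps}\,\big|\,\PP^F_{t/\eps}\big)\le Ce^{Ct},
\end{equation}
where $C$ depends on $F$ but not on $\eps$.

\smallskip
\noindent\underline{\emph{Viscosity:}}
There is a finite, even, compactly supported measure $\mu\ge0$ on $\R$ such that, for all $k,t\in\R$,
\begin{equation}\label{eq:mu}
\lim_{\eps\to0}\sum_xe^{-i\eps kx}\,\E\big[r_x^\parallel(t/\eps)\,r_0^\parallel(0)\big]=\int e^{-ikvt}\,\mu(\mathrm dv).
\end{equation}
The Green--Kubo limit
\begin{equation}\label{eq:GK}
\nu:=\lim_{T\to\infty}\frac1\theta\int_0^T\Big(1-\frac sT\Big)\sum_x\E[j_x(s)j_0(0)]\dd s
\end{equation}
exists, and
\begin{equation}\label{eq:nu}
\frac\theta a\,|\partial_\tau c|\ \le\ \nu=\frac1{2a\tau}\int|v^2-c^2|\,\max\{|v|,c\}\,\mu(\mathrm dv)\ <\ \infty .
\end{equation}
Unless $W$ is a quadratic polynomial, for each $\theta$ one has $\nu>0$ for all $\tau$ outside a discrete subset of $(0,\infty)$.

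Furthermore, let $w^0\in C_c^\infty(\R)$ and $\delta=o(\eps^{3/4})$, and let the initial law $\PP'$ have density proportional to $\exp\big(c^2\delta\theta^{-1}\sum_x\partial_Xw^0(\eps x)\,r_x^\perp\big)$ with respect to $\PP$. Let $w_\eps$ solve \eqref{eq:KV} with $w_\eps(0)=w^0$ and $\partial_tw_\eps(0)=0$. Then, for every $t\ge0$,
\begin{equation}\label{eq:main3}
\E'\langle\mathsf r_{\eps\delta}(t),\varphi\rangle=\langle\partial_Xw_\eps(t),\varphi\rangle+o(\eps).
\end{equation}

\smallskip
\noindent\underline{\emph{Anomalous heat conduction:}}
There is $c_0>0$ such that, for all sufficiently small $\lambda>0$,
\begin{equation}\label{eq:kappa}
\kappa(\lambda):=\frac1{\theta^2}\int_0^\infty e^{-\lambda s}\sum_x\E[J_x(s)J_0(0)]\dd s\ \ge\ c_0\,\lambda^{-1/3}.
\end{equation}
\end{theorem}

For $\delta\ge\sqrt\eps$, estimate \eqref{eq:main1} gives the wave equation up to times $t=o(1/\delta)$. The choice $\delta=\sqrt\eps$ and $\PP'=\PP$ describes equilibrium fluctuations. By the entropy inequality, \eqref{eq:main2} implies that the macroscopic bond profile at time $t$ is $F(\cdot-ct)$. Thus bends and loops of any size travel along the hot string without changing shape.

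\begin{remark}[Value of the viscosity]\label{rem:value}
Two further statements are proved in Section~\ref{subsec:concl}.

a) If $W(r)=U(|r|)$ and $U'(\rho)/\rho$ is monotone and not constant, then $\nu>0$ for all $\theta,\tau>0$.

b) Suppose that $W(r)-\tau r\cdot e_1$ has a unique minimizer $a_0e_1$, which is nondegenerate. Put $c_L^2=\partial_{11}W(a_0e_1)$ and $c_T^2=\tau/a_0$. Then
\[
\lim_{\theta\to0}\frac\nu\theta=\frac{|c_L^2-c_T^2|\,\max\{c_L,c_T\}}{2a_0\tau c_L^2}.
\]
Here the long-time limit \eqref{eq:GK} is taken first.
\end{remark}

\begin{remark}[Scope]
We do not identify $\mu$ at fixed $\theta$. Under the ergodic hypothesis, it consists of atoms at $0$ and at the two longitudinal sound velocities, and \eqref{eq:nu} then expresses $\nu$ through thermodynamic functions alone. Statement \eqref{eq:main3} identifies the first-order correction for bounded $t$. It does not give exponential decay on the time scale $t\sim1/\eps$. We do not claim that the exponent in \eqref{eq:kappa} is optimal.
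\end{remark}

\section{Convergence of solutions}\label{sec:conv}

In Section~\ref{subsec:angular} we derive the estimate on the residual stress on which the whole paper rests. It is applied to the Riemann invariants in Section~\ref{subsec:riemann}, and the first part of Theorem~\ref{thm:main} follows in Section~\ref{subsec:first}.

We write $\|\cdot\|_q$ for the norm of $L^q(\PP)$ and set $\|Y\|_*=\sup_{q\ge1}\|Y\|_q/q$. Since $\E\exp(|Y|/(C\|Y\|_*))\le2$ with a universal $C$, the entropy inequality gives
\begin{equation}\label{eq:entropy}
\E'|Y|\le C\,\|Y\|_*\,\big(1+H(\PP'|\PP)\big).
\end{equation}
The same holds with any other reference measure in place of $\PP$.

\subsection{Balance of angular momentum}\label{subsec:angular}

For $\xi,\zeta\in\R^d$ let $\xi\wedge\zeta=(\xi\cdot e_2)(\zeta\cdot e_1)-(\xi\cdot e_1)(\zeta\cdot e_2)$. Frame indifference gives $r_x\wedge\sigma_x=0$, that is, $r_x^\perp(\tau+\sigma_x^\parallel)=(a+r_x^\parallel)\sigma_x^\perp$. Hence
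\begin{equation}\label{eq:wedge}
a\,j_x=\ti r_x\wedge\ti\sigma_x .
\end{equation}

Fix an even $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$, $\chi(0)>0$, and $\int\chi=1$. For $\ell\ge1$, let $\chi_\ell$ be the probability on $\Z$ proportional to $\chi(\cdot/\ell)$. Define
\[
\bar r=\chi_\ell*\ti r,\qquad \bar p=\chi_\ell*p,\qquad b_x=\bar r_x\wedge\ti\sigma_x-\bar p_x\wedge p_x .
\]
The displacement of an atom from the local mean position is
\[
z_x=\sum_n\gamma_\ell(n)\,\ti r_{x+n},\qquad \gamma_\ell(n)=\sum_{m\le n}\chi_\ell(m)-\mathbf 1_{\{n\ge0\}} .
\]
Note that $|\chi_\ell|\le C\ell^{-1/2}$ and $|\gamma_\ell|\le C\ell^{1/2}$. Since $\gamma_\ell(n-1)-\gamma_\ell(n)=\mathbf 1_{\{n=0\}}-\chi_\ell(n)$, we have $\nabla^+z=\ti r-\bar r$ and $\dot z=p-\bar p$. Using $p_x\wedge p_x=0$, we obtain
\begin{align*}
\frac{\mathrm d}{\mathrm ds}(z_x\wedge p_x)&=-\bar p_x\wedge p_x+z_x\wedge\nabla^-\ti\sigma_x,\\
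\nabla^-(z_{x+1}\wedge\ti\sigma_x)&=(\ti r_x-\bar r_x)\wedge\ti\sigma_x+z_x\wedge\nabla^-\ti\sigma_x .
\end{align*}
Subtracting gives
\begin{equation}\label{eq:virial}
\ti r_x\wedge\ti\sigma_x=b_x-\frac{\mathrm d}{\mathrm ds}(z_x\wedge p_x)+\nabla^-(z_{x+1}\wedge\ti\sigma_x).
\end{equation}

\begin{lemma}[Residual stress]\label{lem:stress}
Let $g_x\in C^1([0,T])$ vanish for all but finitely many $x$. Then, with $C$ independent of $g$, $T$, and $\ell$,
\begin{align}
\Big\|\int_0^T\sum_xg_x(aj_x-b_x)\dd s\Big\|_*&\le C\ell^{1/2}\Big(|g(0)|+|g(T)|+\int_0^T\big(|\dot g|+|\nabla^+g|\big)\dd s\Big),\label{eq:short}\\
\Big\|\int_0^T\sum_xg_xb_x\dd s\Big\|_*&\le C\ell^{-1/2}\int_0^T|g|\dd s.\label{eq:long}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:wedge} and \eqref{eq:virial}, the integral in \eqref{eq:short} equals
\begin{equation}\label{eq:parts}
-\Big[\sum_xg_x\,z_x\wedge p_x\Big]_0^T+\int_0^T\sum_x\big(\dot g_x\,z_x\wedge p_x-\nabla^+g_x\,z_{x+1}\wedge\ti\sigma_x\big)\dd s .
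\end{equation}
At each time the configuration has law $\PP$. Each sum in \eqref{eq:parts} and \eqref{eq:long} is a quadratic form in $\ti r,p,\ti\sigma$, and has mean zero by \eqref{eq:static}. Its Hilbert--Schmidt norm is at most a constant times the $\ell^2$-norm of the weight, multiplied by $|\gamma_\ell|$ in \eqref{eq:parts} and by $|\chi_\ell|$ in \eqref{eq:long}. Lemma~\ref{lem:forms} and Minkowski's inequality give the claim.
\end{proof}

In particular, let $\psi\in C^1([0,T]\times\R)$ vanish for $|X|\ge R$. Applying the lemma on $[0,T/\eps]$ with $g_x(s)=\eps\psi(\eps s,\eps x)$ and $\ell=1/\eps$, we find
\begin{equation}\label{eq:jbound}
\Big\|\int_0^T\sum_x\psi(t,\eps x)\,j_x(t/\eps)\dd t\Big\|_*\le C_R(1+T)\,\|\psi\|_{C^1}.
\end{equation}
This improves on the static bound by a factor $\sqrt\eps$.

\subsection{Transport of the Riemann invariants}\label{subsec:riemann}

For $\varphi\in C_c^\infty(\R)$ and $u\in\R$, set
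\begin{equation}\label{eq:Phi}
\Phi^\pm(u,s)=\sum_x\varphi(\eps(x-u))\,\big(p_x^\perp(s)\mp c\,r_x^\perp(s)\big).
\end{equation}
By Lemma~\ref{lem:forms}, $\|\Phi^\pm(u,s)\|_*\le C\eps^{-1/2}$.

\begin{lemma}[Transport]\label{lem:transport}
For all $u,s\in\R$,
\[
\|\Phi^\pm(u\pm cs,s)-\Phi^\pm(u,0)\|_*\le C\big(\sqrt{\eps|s|}+\eps|s|\big).
\]
The constant depends on $\varphi$ only through its $C^2$-norm and the diameter of its support.
\end{lemma}

\begin{proof}
By stationarity and the triangle inequality we may assume $0\le s\le1/\eps$. With $g_x(s)=\varphi(\eps(x-u\mp cs))$, summation by parts gives
\[
\frac{\mathrm d}{\mathrm ds}\Phi^\pm(u\pm cs,s)=-\sum_x\nabla^+g_x\,j_x+\sum_x\Big((\dot g_x\pm c\nabla^-g_x)\,p_x^\perp\mp c\,(\dot g_x\pm c\nabla^+g_x)\,r_x^\perp\Big).
\]
The coefficients in the last sum have $\ell^2$-norm $O(\eps^{3/2})$, so that this sum contributes at most $C\eps^{3/2}s$. The weight $\nabla^+g$ has norm $O(\eps^{1/2})$, and its time derivative and discrete gradient have norm $O(\eps^{3/2})$. For $s\ge1$, Lemma~\ref{lem:stress} with $\ell=s$ bounds the contribution of $j$ by $C\sqrt{\eps s}$. For $s\le1$, Lemma~\ref{lem:forms} bounds it by $C\eps^{1/2}s$.
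\end{proof}

\subsection{Proof of the first part of Theorem~\ref{thm:main}}\label{subsec:first}

For solutions of \eqref{eq:wave}, the distribution $\partial_tw\mp c\,\partial_Xw$ is translated with velocity $\pm c$. Thus \eqref{eq:main1} follows from Lemma~\ref{lem:transport} with $s=t/\eps$ and $u=\mp cs$, upon multiplying by $\eps/\delta$ and using \eqref{eq:entropy}.

For \eqref{eq:main2} we use \textsc{Yau}'s relative entropy method \cite{Yau}. In the rest of this proof we center the variables at the travelling wave,
\[
\ti r_x=r_x-F_x,\qquad\ti p_x=p_x-V_x,\qquad\ti\sigma_x=\sigma_x-c^2F_x .
\]
We write $O_*(\alpha)$ for a function of the configuration at time $s$ whose $\|\cdot\|_*$-norm \emph{under $\PP_s^F$} is at most $C\alpha$. Since $|c^2F_x|=\tau$, the one-site normalizations of $\PP^F_s$ and $\PP$ agree. Therefore
\[
\Lambda_s:=\theta\log\frac{\mathrm d\PP_s^F}{\mathrm d\PP}=\sum_x\Big(V_x\cdot(p_x-cr_x)-\frac12|V_x|^2\Big).
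\]
As the flow preserves $\PP$, the function $H(s)=H(\PP_s'|\PP_s^F)$ satisfies
\[
\theta H(s)=\E_0^F\big[\Lambda_0(\omega(0))-\Lambda_s(\omega(s))\big].
\]
In particular, it is finite and continuous.

Only $O(1/\eps)$ sites are involved in $\Lambda_s$, and $\dot V=-c\nabla^\pm V+O(\eps^2)$. Moreover, $\frac{\mathrm d}{\mathrm ds}\sum_x|V_x|^2=O(\eps)$, this being a Riemann sum of a derivative. Hence
\[
\frac{\mathrm d}{\mathrm ds}\Lambda_s(\omega(s))=-\sum_x\nabla^+V_x\cdot(\ti\sigma_x-c^2\ti r_x)+O_*(\eps).
\]
Let $\Omega_x$ be the skew matrix $-ca^{-2}(F'\otimes F-F\otimes F')$ evaluated at $\eps(x-cs)$. Since $F\cdot F'=0$, we have $\nabla^+V_x=\eps\Omega_xF_x+O(\eps^2)$. Frame indifference gives
\[
0=\sigma_x\cdot\Omega_xr_x=\Omega_xF_x\cdot(\ti\sigma_x-c^2\ti r_x)+\ti\sigma_x\cdot\Omega_x\ti r_x ,
\]
so that
\[
\frac{\mathrm d}{\mathrm ds}\Lambda_s(\omega(s))=\eps\sum_x\ti\sigma_x\cdot\Omega_x\ti r_x+O_*(\eps).
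\]

We apply \eqref{eq:virial} to $(\ti r,\ti p,\ti\sigma)$ in each coordinate plane, with the corresponding entry of $\eps\Omega$ as weight and with $\ell=\eta/\eps$, $\eta\in(0,1)$. These variables solve \eqref{eq:newton} up to deterministic sources of size $O(\eps^2)$. The sources add to the integrand linear forms with $O(1/\eps)$ coefficients of size $O(\eps^3\ell)$, which are $O_*(\eps)$. All quadratic forms are centered under $\PP^F_s$, because the first identity in \eqref{eq:static} is rotation invariant. As in Lemma~\ref{lem:stress}, the boundary terms are $O_*(\eta^{1/2})$ and the integrands are $O_*(\eps\eta^{-1/2})$. Applying \eqref{eq:entropy} at each time, we get
\[
H(s)\le C\eta^{1/2}\big(1+H(s)\big)+C\eps\eta^{-1/2}\int_0^s\big(1+H(s')\big)\dd s' .
\]
We fix $\eta$ with $C\eta^{1/2}\le1/2$ and conclude by Gronwall's lemma. This covers $\eps\le\eta$. For $\eps>\eta$, the derivative of $\Lambda_s(\omega(s))$ is itself $O_*(\eps\eta^{-1/2})$, and the same inequality holds. \qed

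\section{Viscosity}\label{sec:visc}

By \eqref{eq:short}, the residual stress can be replaced by a quadratic function of macroscopic fluctuation fields. We construct $\mu$ in Section~\ref{subsec:spectrum}, study these fields in Section~\ref{subsec:fields}, and compute the limiting variance of the residual stress in Section~\ref{subsec:variance}. The proof is completed in Section~\ref{subsec:concl}.

\subsection{The velocity spectrum}\label{subsec:spectrum}

The next lemma is close to the hydrodynamic projection theorem of \textsc{Doyon} \cite{DoyonEuler}, which is formulated with generalized limits. We need an actual limit, and obtain it from positivity along space-like lines. The idea is related to the existence of directional derivatives at boundary points for bounded holomorphic functions of two variables \cite{AMY}.

\begin{lemma}[Existence of $\mu$]\label{lem:mu}
There is a finite even measure $\mu\ge0$ satisfying \eqref{eq:mu}. It is supported in $[-v_*,v_*]$, where $v_*$ is the constant of Lemma~\emph{\ref{lem:cone}}.
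\end{lemma}

\begin{proof}
Put $\Gamma(x,s)=\E[r_x^\parallel(s)r_0^\parallel(0)]$ and $S(k,s)=\sum_xe^{-ikx}\Gamma(x,s)$. For real $k$, the function $S(k,\cdot)$ is positive definite, so that $|S(k,s)|\le S(k,0)=\E(r_0^\parallel)^2$. Likewise, \eqref{eq:newton} and the Cauchy--Schwarz inequality give $|\partial_sS(k,s)|\le C|k|$. By \eqref{eq:cov}, $S(\cdot,s)$ is holomorphic and bounded by $Ce^{v_*|s|}$ for $|\operatorname{Im}k|\le1$. The three-lines theorem improves this to
\[
|S(k,s)|\le Ce^{v_*|s||\operatorname{Im}k|}\qquad\text{for }|\operatorname{Im}k|\le1 .
\]
By the Arzel\`a--Ascoli and Vitali theorems, every sequence $\eps\to0$ has a subsequence along which $S(\eps k,t/\eps)\to S_0(k,t)$ for all $k\in\mathbb C$ and $t\in\R$. The limit is continuous, entire in $k$, and bounded by $Ce^{v_*|t||\operatorname{Im}k|}$.

Let $\alpha\in\R$ with $v_*|\alpha|<1$. By \eqref{eq:cov}, the series $D_\alpha(s)=\sum_x\Gamma(x,s+\alpha x)$ converges locally uniformly. It is the limit, as $n\to\infty$, of the covariances of the stationary processes $s\mapsto n^{-1/2}\sum_{x=1}^nr_x^\parallel(s+\alpha x)$, and is thus positive definite. By Bochner's theorem, the limit
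\[
M(\alpha)=\lim_{\lambda\downarrow0}\lambda\int_0^\infty e^{-\lambda s}D_\alpha(s)\dd s
\]
exists. On the other hand, as $\lambda\downarrow0$,
\begin{align*}
\int_0^\infty e^{-\lambda s}S(i\alpha\lambda,s)\dd s&=\sum_x\int_{-\alpha x}^\infty e^{-\lambda s}\,\Gamma(x,s+\alpha x)\dd s\\
&=\int_0^\infty e^{-\lambda s}D_\alpha(s)\dd s+O(1),
\end{align*}
because $|\Gamma(x,s+\alpha x)|\le Ce^{-|x|}$ for $s$ between $-\alpha x$ and $0$. We replace $\lambda$ by $\eps\lambda$, multiply by $\eps$, and use dominated convergence to find
\[
\int_0^\infty e^{-\lambda t}S_0(i\alpha\lambda,t)\dd t=\frac{M(\alpha)}\lambda\qquad\text{for all }\lambda>0 .
\]
The left-hand side is holomorphic in $\alpha$ for $v_*|\alpha|<1$. Write $M(\alpha)=\sum_nM_n\alpha^n$ and $S_0(k,t)=\sum_nf_n(t)k^n$. Comparing coefficients, the Laplace transform of $f_n$ is $i^{-n}M_n\lambda^{-n-1}$. Thus $f_n(t)=M_n(-it)^n/n!$ for $t\ge0$.

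Consequently, $S_0(k,t)=f(kt)$ for $t\ge0$, with an entire function $f$ which does not depend on the subsequence. This extends to $t<0$, since $S(k,-s)=S(-k,s)$. The function $f=S_0(1,\cdot)$ is positive definite and satisfies $|f(z)|\le Ce^{v_*|\operatorname{Im}z|}$. Hence it is the Fourier transform of a finite measure $\mu\ge0$ supported in $[-v_*,v_*]$. By time reversal, $f$ and $\mu$ are even.
\end{proof}

\subsection{Fluctuation fields}\label{subsec:fields}

For $\sharp\in\{\parallel,\perp\}$ put $(\xi^{\sharp,0},\xi^{\sharp,1},\xi^{\sharp,2})=(r^\sharp,p^\sharp,\sigma^\sharp)$. Let $\mu^\parallel=\mu$, and let $\mu^\perp$ be the measure with mass $\theta/(2c^2)$ at each of the points $\pm c$. A \emph{$\sharp$-field} is a family of random variables
\[
Y_\eps=\sqrt\eps\,\sum_{n=0}^2\int\sum_x\psi_n(t,\eps x)\,\xi_x^{\sharp,n}(t/\eps)\dd t,\qquad\psi_n\in C_c^\infty(\R^2).
\]
Its \emph{symbol} is the function
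\[
\widehat Y(X,v)=\sum_{n=0}^2(-v)^n\int\psi_n(t,X+vt)\dd t
\]
in $L^2(\mathrm dX\otimes\mu^\sharp)$. By Lemma~\ref{lem:forms}, a field is bounded in every $L^q(\PP)$, $q<\infty$, uniformly in $\eps$.

\begin{lemma}[Covariance and decoupling]\label{lem:fields}\leavevmode
\begin{enumerate}[label=\emph{(\roman*)}]
\item Every $\sharp$-field satisfies $\E Y_\eps^2\to\|\widehat Y\|^2$.
\item If $Y,Y'$ are $\parallel$-fields and $Z,Z'$ are $\perp$-fields, then
\[
\E[Y_\eps Y'_\eps Z_\eps Z'_\eps]-\E[Y_\eps Y'_\eps]\,\E[Z_\eps Z'_\eps]\to0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose first that $\psi_1=\psi_2=0$. For $\parallel$-fields, the claim follows from \eqref{eq:mu} and Plancherel's theorem. For $\perp$-fields, it follows from Lemma~\ref{lem:transport}, since the two variables $p^\perp_0\mp cr^\perp_0$ are uncorrelated and have variance $2\theta$.

Next, replace a term with index $n+1$ and test function $\partial_X\psi$ by the term with index $n$ and test function $\partial_t\psi$. This leaves the symbol unchanged. By \eqref{eq:newton}, it changes the field by $O(\eps)$ in $L^2(\PP)$. Hence (i) holds whenever $\psi_1,\psi_2\in\partial_X^2C_c^\infty(\R^2)$. This space is dense in $L^1_tL^2_X$, and the norms of the $\psi_n$ in $L^1_tL^2_X$ control both $\limsup_\eps\|Y_\eps\|_2$ and $\|\widehat Y\|$. This proves (i).

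(ii) Fields of a given type form a vector space and have bounded moments. It therefore suffices to prove asymptotic independence in the form
\begin{equation}\label{eq:char}
\E e^{i(Y_\eps+Z_\eps)}-\E e^{iY_\eps}\,\E e^{iZ_\eps}\to0 .
\end{equation}
By \eqref{eq:jbound} we may replace $\sigma^\perp$ by $c^2r^\perp$ in $Z_\eps$. By Lemma~\ref{lem:transport} we may then assume that
\[
Z_\eps=\sqrt\eps\sum_x\big(f(\eps x)\,r_x^\perp(0)+g(\eps x)\,p_x^\perp(0)\big),\qquad f,g\in C_c^\infty(\R).
\]
We show that $Y_\eps$, too, is almost a sum of local functions of the initial data.

Fix $\beta\in\R$ and consider the $\parallel$-fields whose test functions are supported in $\{X<\beta-v_*|t|\}$. By \eqref{eq:local}, they depend only on the initial data at sites with $\eps x<\beta$, up to $o(1)$ in $L^2(\PP)$. Their symbols are dense in $L^2((-\infty,\beta)\times\R;\mathrm dX\otimes\mu)$. Indeed, let $\psi_0(t,X)=\rho^{(n)}(t)\phi(X)$ with $\phi\in C_c^\infty(-\infty,\beta)$, and let $\rho$ tend to a Dirac mass. The symbol then tends to $(-v)^n\phi^{(n)}(X)$. For each $n$, the functions $\phi^{(n)}$ are dense in $L^2(-\infty,\beta)$, since this space contains no nonzero polynomial. Moreover, polynomials are dense in $L^2(\mu)$, since $\mu$ has compact support. The same statements hold for right half-lines.

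Partition $\R$ into intervals $I_m=[mh,(m+1)h)$. Only $O(1/h)$ of them meet the supports of $f$, $g$, or $\widehat Y(\cdot,v)$, $|v|\le v_*$, and we discard the others. For each $m$, choose $\parallel$-fields $Y_m^-$ and $Y_m^+$ whose symbols are within $h^2$ of $\mathbf 1_{I_m}\widehat Y$, and which depend, up to $o(1)$, only on the sites with $\eps x<(m+1)h$ and $\eps x\ge mh$, respectively. By (i), $\limsup_\eps\|Y_m^--Y_m^+\|_2\le2h^2$.

Let $Y_m$ be the conditional expectation of $Y_m^-$ given the initial data at the sites with $\eps x\in I_m$. Since $\PP$ is a product measure, this conditional expectation is the composition of those for the two half-lines. Hence $\limsup_\eps\|Y_m-Y_m^-\|_2\le2h^2$. Using (i) again, we obtain
\[
\limsup_{\eps\to0}\Big\|Y_\eps-\sum_mY_m\Big\|_2\le Ch,\qquad\limsup_{\eps\to0}\|Y_m\|_2\le Ch^{1/2}.
\]
Split $Z_\eps=\sum_mZ_m$ according to the same intervals, so that $\limsup_\eps\|Z_m\|_4\le Ch^{1/2}$. The pairs $(Y_m,Z_m)$ are independent. Under the reflection, $Y_m$ is even and $Z_m$ is odd. Therefore
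\[
\big|\E e^{i(Y_m+Z_m)}-\E e^{iY_m}\,\E e^{iZ_m}\big|=\big|\Cov(e^{iY_m},\cos Z_m)\big|\le\|Y_m\|_2\,\|Z_m\|_4^2 ,
\]
which is at most $Ch^{3/2}+o(1)$. Summing over $m$, the modulus of the left-hand side of \eqref{eq:char} has upper limit at most $Ch^{1/2}$. We conclude by letting $h\to0$.
\end{proof}

We now pass to products at equal times. A \emph{bilinear field} $B_\eps$ is a finite sum of terms
\[
\eps\int_0^T\sum_{x,x'}A(t,\eps x,\eps x')\,\xi_x^{\parallel,n}(t/\eps)\,\xi_{x'}^{\perp,n'}(t/\eps)\dd t,
\]
where $A\in C_c([0,T]\times\R^2)$ and $(n,n')\ne(2,2)$. Its symbol $\widehat B$ is the sum of the functions
\[
(-v)^n(-v')^{n'}\int_0^TA(t,X+vt,X'+v't)\dd t
\]
in $L^2(\mathrm dX\otimes\mu^\parallel\otimes\mathrm dX'\otimes\mu^\perp)$.

\begin{lemma}[Bilinear fields]\label{lem:bilinear}
Every bilinear field satisfies $\E B_\eps^2\to\|\widehat B\|^2$.
\end{lemma}

\begin{proof}
Each term has mean zero by reflection symmetry. By Lemma~\ref{lem:forms}, the norms of the kernels in $L^1_tL^2_{X,X'}$ control $\limsup_\eps\|B_\eps\|_2$. They also control $\|\widehat B\|$. We may thus assume that all kernels have the form $\rho(t)f(X)g(X')$ with $\rho\in C_c^\infty(0,T)$ and $f,g\in C_c^\infty(\R)$.

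Each integrand is then $\rho(t)$ times a product of two factors. Since $(n,n')\neq(2,2)$, equation \eqref{eq:newton} shows that one of them, say $\sqrt\eps\sum_xf(\eps x)\xi_x^{\parallel,n}(t/\eps)$, is Lipschitz in $t$ with values in $L^4(\PP)$, uniformly in $\eps$. Split $\rho$ by a smooth partition of unity into pieces of width $h$. On each piece, replace the Lipschitz factor by a smooth time average over that piece. We obtain a finite sum $\sum_mY_mZ_m$ of products of a $\parallel$-field and a $\perp$-field, with
\[
\Big\|B_\eps-\sum_mY_mZ_m\Big\|_2+\Big\|\widehat B-\sum_m\widehat Y_m\otimes\widehat Z_m\Big\|\le Ch .
\]
By Lemma~\ref{lem:fields}, $\E(\sum_mY_mZ_m)^2\to\|\sum_m\widehat Y_m\otimes\widehat Z_m\|^2$. We let $h\to0$.
\end{proof}

\subsection{Limit of the residual stress}\label{subsec:variance}

Until \eqref{eq:GK} is proved, $\nu$ denotes the integral expression in \eqref{eq:nu}. Set
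\[
\Sigma(k,s)=\sum_xe^{-ikx}\,\E[j_x(s)j_0(0)],\qquad N_\eps(k,t)=\frac1\eps\int_0^t(t-t')\,\Sigma(\eps k,t'/\eps)\dd t' .
\]
By stationarity and time reversal, $\Sigma$ is real and even in $s$.

\begin{lemma}[Variance of the residual stress]\label{lem:variance}
For all $k\in\R$ and $T\ge0$ we have $N_\eps(k,T)\to\theta\nu T$. Moreover, $|N_\eps(k,T)|\le C(1+|k|)^2$, uniformly in $\eps$ and for bounded $T$.
\end{lemma}

\begin{proof}
Put $I_x=\int_0^Tj_x(t/\eps)\dd t$. We first show that, for $f\in C_c^\infty(\R)$,
\begin{equation}\label{eq:white}
\E\Big(\sum_xf(\eps x)I_x\Big)^2\to2\theta\nu T\,\|f\|_{L^2}^2 .
\end{equation}
Let $\eta\in(0,1)$ and $\ell=\eta/\eps$. By \eqref{eq:short}, $a\sum_xf(\eps x)I_x$ differs by at most $C\eta^{1/2}$ in $L^2(\PP)$ from
\[
B_\eps=\int_0^T\sum_xf(\eps x)\big(\bar r_x^\perp\sigma_x^\parallel-\bar p_x^\perp p_x^\parallel+\bar p_x^\parallel p_x^\perp-\bar r_x^\parallel\sigma_x^\perp\big)(t/\eps)\dd t .
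\]
Up to a normalizing factor which tends to $1$, this is a bilinear field. With $\psi(t,X)=\mathbf 1_{[0,T]}(t)f(X)$, its symbol is
\[
\widehat B=(v-v')\int\frac1\eta\,\chi\Big(\frac{X-X'+(v-v')t}\eta\Big)\big(v\,\psi(t,X+vt)+v'\psi(t,X'+v't)\big)\dd t .
\]
It vanishes for $v=v'$. For $v\ne v'$, we parametrize $(X,X')$ by the point $(t_0,X_0)$ at which the two lines cross: $X=X_0-vt_0$ and $X'=X_0-v't_0$. The Jacobian is $|v-v'|$. With $h=\eta/|v-v'|$, we find
\[
|\widehat B|=\Big|\int\chi(u)\big(v\,\psi(t_0+hu,X_0+vhu)+v'\psi(t_0+hu,X_0+v'hu)\big)\dd u\Big| .
\]
The norm of this function in $L^2(\mathrm dt_0\,\mathrm dX_0)$ is at most $(|v|+|v'|)\|\psi\|_{L^2}$, and it tends to $|v+v'|\,\|\psi\|_{L^2}$ as $\eta\to0$. By Lemma~\ref{lem:bilinear} and dominated convergence,
\begin{align*}
\lim_{\eta\to0}\lim_{\eps\to0}\E B_\eps^2&=\|\psi\|_{L^2}^2\iint|v-v'|\,(v+v')^2\,\mu(\mathrm dv)\,\mu^\perp(\mathrm dv')\\
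&=\frac{\theta T}{c^2}\,\|f\|_{L^2}^2\int|v^2-c^2|\,\max\{|v|,c\}\,\mu(\mathrm dv).
\end{align*}
Since $a^2c^2=a\tau$, this proves \eqref{eq:white}.

Now choose real $f_1,f_2\in C_c^\infty(\R)$ such that $\int f_2=1$ and $f_1=1$ within distance $v_*T+1$ of the support of $f_2$. We have $\sum_xe^{-i\eps kx}\E[I_xI_0]=2\eps N_\eps(k,T)$. By \eqref{eq:cov},
\[
\E\Big[\sum_xf_1(\eps x)e^{-i\eps kx}I_x\ \sum_{x'}f_2(\eps x')e^{i\eps kx'}I_{x'}\Big]=2N_\eps(k,T)\,\eps\sum_{x'}f_2(\eps x')+o(1),
\]
uniformly in $k$. By \eqref{eq:white} and polarization, the left-hand side tends to $2\theta\nu T$. By \eqref{eq:jbound}, it is bounded by $C(1+|k|)^2$.
\end{proof}

\subsection{Proof of the second part of Theorem~\ref{thm:main}}\label{subsec:concl}

Lemma~\ref{lem:mu} gives \eqref{eq:mu}. The quantity under the limit in \eqref{eq:GK} is $N_{1/T}(0,1)/\theta$. Hence Lemma~\ref{lem:variance} shows that the limit exists and is given by the integral in \eqref{eq:nu}.

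\subsubsection{Positivity}
Apply Lemma~\ref{lem:fields}(i) to test functions $\rho(t)f(X)$ and let $\rho\ge0$ tend to a Dirac mass. For $r^\parallel$ and $p^\parallel$, the fields approach their time-zero versions uniformly in $\eps$, by \eqref{eq:newton}. For $\sigma^\parallel-\beta r^\parallel$, $\beta\in\R$, we use Jensen's inequality. This gives
\begin{equation}\label{eq:moments}
\mu(\R)=\theta\,\partial_\tau a,\qquad\int v^2\dd\mu=\theta,\qquad\int(v^2-\beta)^2\dd\mu\le\E(\sigma_0^\parallel-\beta r_0^\parallel)^2 .
\end{equation}
Consequently,
\[
\nu\ge\frac c{2a\tau}\Big|\int(v^2-c^2)\dd\mu\Big|=\frac{c\,\theta}{2a\tau}\,|1-c^2\partial_\tau a|=\frac\theta a\,|\partial_\tau c| .
\]
The function $c(\theta,\cdot)$ is real analytic on $(0,\infty)$. If it is constant, then $a$ is linear in $\tau$. The Laplace transform of $e^{-W/\theta}$, which is radial, is then Gaussian, and $W$ is a quadratic polynomial. Otherwise the zeros of $\partial_\tau c$ are isolated.

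\subsubsection{The Kelvin--Voigt correction}
Let
\[
S_\eps(k,t)=\frac{c^2}\theta\sum_xe^{-i\eps kx}\,\E[r_x^\perp(t/\eps)\,r_0^\perp(0)],\qquad k_\eps=\frac2\eps\sin\frac{\eps k}2 .
\]
By \eqref{eq:newton}, $\ddot r^\perp-c^2\nabla^+\nabla^-r^\perp=\nabla^+\nabla^-j$. We apply this to both factors, using stationarity, and obtain
\[
(\partial_t^2+c^2k_\eps^2)^2S_\eps=\frac{c^2k_\eps^4}\theta\,\Sigma(\eps k,t/\eps)=\frac{\eps c^2k_\eps^4}\theta\,\partial_t^2N_\eps .
\]
The function $S_\eps$ is even in $t$. At $t=0$ we have $S_\eps=1$ and $(\partial_t^2+c^2k_\eps^2)S_\eps=0$, since $\E[j_0r_0^\perp]=0$ by \eqref{eq:static}. The fundamental solution of $(\partial_t^2+\alpha^2)^2$ is
\[
G_\alpha(t)=\frac{\sin\alpha t-\alpha t\cos\alpha t}{2\alpha^3},
\]
and $|G_\alpha''(t)|\le t$. Duhamel's formula and two integrations by parts give
\[
S_\eps(k,t)=\cos(ck_\eps t)+\frac{\eps c^2k_\eps^4}\theta\int_0^tG_{ck_\eps}''(t-t')\,N_\eps(k,t')\dd t' .
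\]
By Lemma~\ref{lem:variance},
\begin{equation}\label{eq:expansion}
S_\eps(k,t)=\cos(ckt)+\eps\nu c^2k^4\,G_{ck}(t)+o(\eps)
\end{equation}
for each $k$, and the remainder is at most $C\eps(1+|k|)^6$. The Fourier multiplier $m$ of \eqref{eq:KV} solves $\ddot m+\eps\nu k^2\dot m+c^2k^2m=0$ with $m(0)=1$ and $\dot m(0)=0$. By Duhamel's formula, it also has the expansion \eqref{eq:expansion}, with the same bound on the remainder.

Put $Y=\langle\mathsf r_{\eps\delta}(t),\varphi\rangle$ and $L=c^2\delta\theta^{-1}\sum_x\partial_Xw^0(\eps x)r_x^\perp(0)$. On $|k|\le\pi/\eps$, the discrete Fourier transforms of $\varphi$ and $\partial_Xw^0$ agree with the continuous ones up to any power of $\eps$. Plancherel's theorem and dominated convergence therefore give
\[
\E[YL]=\langle\partial_Xw_\eps(t),\varphi\rangle+o(\eps).
\]
It remains to compare $\E'Y$ with $\E[YL]$. By Lemma~\ref{lem:transport}, $Y=Y_0+Y_1$, where $\|Y_1\|_2\le C\eps/\delta$ and $Y_0$ is a linear form in $r^\perp(0),p^\perp(0)$ with $O(1/\eps)$ coefficients of size $O(\eps/\delta)$. The measure $\PP'$ is a product measure, with $\E'p_x^\perp=0$ and $\E'r_x^\perp=\E[r_x^\perp L]+O(\delta^3)$. Thus $\E'Y_0-\E[Y_0L]=O(\delta^2)$. Since $Y_1$ and $L$ are odd under the reflection and $\|L\|_*\le C\delta\eps^{-1/2}\to0$, we also have
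\[
\big|\E'Y_1-\E[Y_1L]\big|=\Big|\E\Big[Y_1\Big(\frac{\sinh L}{\E\cosh L}-L\Big)\Big]\Big|\le C\,\frac\eps\delta\,\big(\delta\eps^{-1/2}\big)^3=o(\eps).
\]
This proves \eqref{eq:main3}. \qed

\begin{proof}[Proof of Remark~\ref{rem:value}]
a) We have $\sigma_0-c^2r_0=g(|r_0|)\,r_0$ with $g(\rho)=U'(\rho)/\rho-c^2$, and this vector has mean zero. By \eqref{eq:static},
\[
\E\big[g(|r_0|)(r_0\cdot e_2)^2\big]=0,\qquad\E\big[g(|r_0|)(r_0\cdot e_1)^2\big]=\theta\,(1-c^2\partial_\tau a).
\]
Given $|r_0|=\rho$, even functions of $n=r_0/\rho$ are averaged over the sphere with weight $\cosh(\tau\rho\,n\cdot e_1/\theta)$. These weights have a monotone likelihood ratio in $|n\cdot e_1|$. Hence the quotient of the conditional means of $(r_0\cdot e_1)^2$ and $(r_0\cdot e_2)^2$ is strictly increasing in $\rho$. Chebyshev's correlation inequality, for the law of $|r_0|$ weighted by $(r_0\cdot e_2)^2$, gives $1-c^2\partial_\tau a\ne0$.

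b) By Laplace's method, $a\to a_0$, $c\to c_T$, and $\partial_\tau a\to c_L^{-2}$ as $\theta\to0$. Integration by parts gives
\[
\theta^{-1}\E(\sigma_0^\parallel-c_L^2r_0^\parallel)^2=\E\,\partial_{11}W(r_0)-2c_L^2+c_L^4\,\partial_\tau a\to0 .
\]
By \eqref{eq:moments}, the measures $\mu/\theta$ have bounded fourth moments and concentrate at $\pm c_L$, with total mass tending to $c_L^{-2}$. The claim follows from \eqref{eq:nu}.
\end{proof}

\section{Anomalous heat conduction}\label{sec:heat}

Like \cite{DoyonDiff,Prosen}, we test the heat current against a quadratic function of long waves. The gain comes from Lemma~\ref{lem:transport}, by which waves of length $1/\eps$ survive for a time $\eps^{-3/2}$. The test function is constructed in Section~\ref{subsec:charge} and used in Section~\ref{subsec:last}.

\subsection{An almost conserved quantity}\label{subsec:charge}

Consider the span of the variables $f(s)$, where $f$ is a polynomial in finitely many components of the $r_x,p_x,\sigma_x$. By \eqref{eq:cov},
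\[
\langle f,g\rangle_\HH=\sum_x\Cov(f_x,g)
\]
is a well-defined nonnegative form on this span, where $f_x$ denotes the translate of $f$. Let $\HH$ be the associated complex Hilbert space, as in \cite{SpohnBook}. Lattice translations act trivially on $\HH$. Time evolution is a strongly continuous unitary group $e^{is\mathsf A}$. The spectral theorem gives
\begin{equation}\label{eq:resolvent}
\theta^2\kappa(\lambda)=\lambda\,\big\langle J_0,(\lambda^2+\mathsf A^2)^{-1}J_0\big\rangle_\HH .
\end{equation}
Fix $\varphi\in C_c^\infty(\R)$ with $\|\varphi\|_{L^2}=1$. With $\Phi^\pm$ as in \eqref{eq:Phi}, define
\[
Q(s)=\int_0^1\big(\Phi^+(u,s)^2-\Phi^-(u,s)^2\big)\dd u .
\]

\begin{lemma}[Energy flux of long waves]\label{lem:charge}
As $\eps\to0$, uniformly for $0\le s\le1/\eps$,
\begin{gather*}
\langle J_0,Q(0)\rangle_\HH=\frac{4c\theta^2+o(1)}\eps,\qquad\|Q(0)\|_\HH^2\le C\eps^{-3},\\
\|Q(s)-Q(0)\|_\HH^2\le\frac{Cs}\eps+o(1).
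\end{gather*}
\end{lemma}

\begin{proof}
As an element of $\HH$,
\[
Q(0)=-4c\sum_nq(n)\,p_n^\perp r_0^\perp,\qquad q(n)=\frac1\eps\int\varphi(X+\eps n)\varphi(X)\dd X .
\]
By independence and \eqref{eq:static}, $\langle J_0,Q(0)\rangle_\HH=4c\theta^2q(1)$ and $\|Q(0)\|_\HH^2=16\theta^2\sum_nq(n)^2$. This gives the first two claims.

An integer shift of $u$ is a lattice translation. Hence the element $\int_\beta^{\beta+1}\Phi^\pm(u,s)^2\dd u$ of $\HH$ does not depend on $\beta$, and $Q(s)-Q(0)$ is represented by
\[
D=\sum_\pm\pm\int_0^1\big(\Phi^\pm(u\pm cs,s)^2-\Phi^\pm(u,0)^2\big)\dd u .
\]
Lemma~\ref{lem:transport} and H\"older's inequality give $\|D\|_2\le C\eps^{-1/2}\sqrt{\eps s}=C\sqrt s$. Moreover, $D$ is a sum of $O(\eps^{-2})$ products of two one-site variables, located within distance $C/\eps$ of the origin and evaluated at times at most $1/\eps$. By \eqref{eq:local}, the sum of $|\Cov(D_x,D)|$ over $|x|\ge C'/\eps$ is $o(1)$ if $C'$ is large. Each of the remaining $O(1/\eps)$ covariances is at most $Cs$.
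\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}\label{subsec:last}

Let $\eta\in(0,1)$, $s_0=\eta/\eps$, and $\overline Q=s_0^{-1}\int_0^{s_0}Q(s)\dd s$. By Lemma~\ref{lem:charge},
\[
\langle J_0,\overline Q\rangle_\HH\ge\frac{4c\theta^2-C\eta^{1/2}-o(1)}\eps\ge\frac{c\theta^2}\eps,
\]
provided that we first fix $\eta$ small and then take $\eps$ small. Furthermore, $\|\overline Q\|_\HH^2\le C\eps^{-3}$, and $\overline Q$ lies in the domain of $\mathsf A$ with
\[
\|\mathsf A\overline Q\|_\HH=s_0^{-1}\|Q(s_0)-Q(0)\|_\HH\le C .
\]
By \eqref{eq:resolvent} and the Cauchy--Schwarz inequality,
\[
\theta^2\kappa(\lambda)\ge\frac{\lambda\,\langle J_0,\overline Q\rangle_\HH^2}{\lambda^2\|\overline Q\|_\HH^2+\|\mathsf A\overline Q\|_\HH^2}\ge\frac{\lambda\,\eps^{-2}}{C(\lambda^2\eps^{-3}+1)} .
\]
The choice $\eps=\lambda^{2/3}$ gives \eqref{eq:kappa}. \qed

\appendix
\section{}

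The first lemma is a standard property of lattice dynamics with Lipschitz forces, see \cite{LLL}.

\begin{lemma}[Well-posedness and propagation]\label{lem:cone}
Equation \eqref{eq:newton} generates a global flow on $\{\sum_xe^{-2|x|}|\omega_x|<\infty\}$, and this flow preserves $\PP$. There is $v_*>0$ with the following property. Let $f,g$ be polynomials in finitely many components of the $r_x,p_x,\sigma_x$, and let $q<\infty$. Then, for all $x\in\Z$, $s\in\R$, and $I\subset\Z$,
\begin{align}
\big\|f_x(s)-\E[f_x(s)\mid(\omega_{x'}(0))_{x'\in I}]\big\|_q&\le C_{f,q}\,e^{v_*|s|-2\dist(x,\Z\setminus I)},\label{eq:local}\\
|\Cov(f_x(s),g)|&\le C_{f,g}\,\min\{1,e^{v_*|s|-2|x|}\}.\label{eq:cov}
\end{align}
\end{lemma}

\begin{proof}
In each of the norms $\sum_{x'}e^{-2|x'-x|}|\omega_{x'}|$, the vector field in \eqref{eq:newton} is globally Lipschitz, with a constant $v_*$ independent of $x$. Hence the flow exists and is $e^{v_*|s|}$-Lipschitz. On periodic configurations it preserves Lebesgue measure, the energy, and the sum of the bonds. It therefore preserves the law of the periodic extension of $(\omega_x)_{|x|\le n}$. Letting $n\to\infty$ shows that it preserves $\PP$.

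Let $\omega'$ agree with $\omega$ on $I$ and be an independent copy elsewhere. The Lipschitz bound gives
\[
\|\omega_x(s)-\omega'_x(s)\|_q\le C_q\,e^{v_*|s|-2\dist(x,\Z\setminus I)} .
\]
Since $DW$ is Lipschitz, H\"older's and Jensen's inequalities yield \eqref{eq:local}. For \eqref{eq:cov}, let $I$ be the set of sites on which $g$ does not depend.
\end{proof}

The second lemma is a form of the Hanson--Wright inequality, see \cite{RV}. By Assumption~\ref{ass}(ii)--(iii), it applies to the centered components of $r_x,p_x,\sigma_x$ under $\PP$ and $\PP_s^F$.

\begin{lemma}[Linear and quadratic forms]\label{lem:forms}
Let $(\xi_x,\zeta_x)_{x\in\Z}$ be independent pairs of centered real random variables with $\|\xi_x\|_q+\|\zeta_x\|_q\le C\sqrt q$ for all $q\ge1$. For finitely supported $g$ and $A$,
\[
\Big\|\sum_xg_x\xi_x\Big\|_*\le C|g|,\qquad\Big\|\sum_{x,x'}A_{xx'}\big(\xi_x\zeta_{x'}-\E[\xi_x\zeta_{x'}]\big)\Big\|_*\le C\Big(\sum_{x,x'}A_{xx'}^2\Big)^{1/2}.
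\]
\end{lemma}

\begin{proof}
Let $q\ge2$. Hoeffding's inequality gives $\|\sum_xg_x\xi_x\|_q\le C\sqrt q\,|g|$. The diagonal part of the quadratic form is a sum of independent centered subexponential variables, and is covered by Bernstein's inequality. The off-diagonal part is four times the average of $\sum_{x\in I,\,x'\notin I}A_{xx'}\xi_x\zeta_{x'}$ over all subsets $I$ of the sites involved. For fixed $I$, we condition on the variables outside $I$ and apply the linear bound twice:
\begin{align*}
\Big\|\sum_{x\in I,\,x'\notin I}A_{xx'}\xi_x\zeta_{x'}\Big\|_q&\le C\sqrt q\,\Big(\sum_{x\in I}\Big\|\sum_{x'\notin I}A_{xx'}\zeta_{x'}\Big\|_q^2\Big)^{1/2}\\
&\le Cq\,\Big(\sum_{x,x'}A_{xx'}^2\Big)^{1/2}.\qedhere
\end{align*}
\end{proof}

\end{document}
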